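# The band structure of a generic periodic medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Thom transversality theorem for Bloch bands in every dimension. It applies to Schrödinger operators with a generic smooth periodic potential, and to waveguides and perforated media in which only the shape of a Dirichlet wall varies. Generically, band crossings obey the von Neumann–Wigner rule, band functions are Morse away from crossings, and each gap edge is attained nondegenerately at exactly one pair ±k. With one or two periodic directions no two bands touch. With three, they meet only at Weyl points. With none, we obtain Arnold's transversality hypothesis for membranes outside a set of infinite codimension.

## 1. Introduction

Borisov and Pankrashkin [BP] showed that coupling two waveguides turns a crossing of dispersion curves into a gap whose edges lie inside the Brillouin zone. Behind such examples is a general question: which crossings and critical points does a typical periodic medium have?

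For a generic family of Hermitian matrices, crossings have codimension three and critical points are nondegenerate. Conjectures that periodic operators behave in this way were made, in various forms, by Avron–Simon, Novikov, Colin de Verdière, Kuchment and Drouot; see [C2], [Dr] and the discussion of Conjecture 5.25 in [Ku]. The difficulty is that a potential or a boundary does not depend on the quasimomentum. It therefore produces only very special families of matrices.

### 1.1. Setting

Let $d\ge2$, and let $L\subset\mathbb R^d$ be a discrete subgroup of rank $\nu$, $0\le\nu\le d$. Let $\Omega\subset\mathbb R^d$ be open, connected and $L$-invariant, with $\Omega/L$ bounded.

Consider $H=-\Delta+V$ with $V$ real, smooth and periodic. We impose Dirichlet conditions on a periodic part of $\partial\Omega$ and Neumann conditions on the rest. We assume that the form domain on $\Omega/L$ embeds compactly in $L^2$. We use two parameter spaces $\mathcal P$, both with the $C^\infty$ topology.

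**(P) Potentials.** The domain is fixed, for instance $\Omega=\mathbb R^d$, and $V$ ranges over $C^\infty(\overline\Omega/L;\mathbb R)$.

**(D) Domains.** Here $V=0$ and a nonempty part $\Sigma$ of the Dirichlet boundary moves by periodic isotopies. We assume that $\Sigma$ is a closed smooth periodic hypersurface, at positive distance from the rest of the boundary, with $\Omega$ on one side of it. Normal graphs over $\Sigma$ give charts on $\mathcal P$.

Both cases include the waveguide of [BP], where $\Sigma$ consists of the outer walls. *Generic* means belonging to a countable intersection of dense open sets. Sets of *infinite codimension* are defined in §2. A generic family with any finite number of parameters avoids such a set.

In Theorems 3 and 4 we allow further symmetry. There $\Gamma$ is a group of isometries containing $L$ as a normal subgroup of finite index, and all data and perturbations are $\Gamma$-invariant. Elsewhere $\Gamma=L$.

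For $k$ in the Brillouin torus $\mathbb T^\nu$, let $H(k)$ be $H$ acting on functions with $u(x+l)=e^{ik\cdot l}u(x)$, $l\in L$. Its eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\cdots$ are even in $k$. Call $k$ *symmetric* if $k=-k$ in $\mathbb T^\nu$.

Near an eigenvalue of multiplicity $m$, the operator $H(k)$ reduces to a smooth Hermitian $m\times m$ matrix $A(k)$ (see §3). A pair $(k,E)$ is called:

* a *critical point* if $E=\lambda_j(k)$ is simple and $\nabla\lambda_j(k)=0$;
* a *crossing* if $E$ is a multiple eigenvalue of $H(k)$;
* a *Weyl point* if $m=2$ and, writing $A=b_0+\sum_{i=1}^3b_i\sigma_i$ with Pauli matrices $\sigma_i$, the differential of $b=(b_1,b_2,b_3)$ is invertible at $k$.

### 1.2. Results

**Theorem 1.** *Let $\nu\ge1$. In each of the cases (P) and (D), a generic $p\in\mathcal P$ has the following properties at all energies.*

*(a) All eigenvalues at symmetric $k$ are simple. At every crossing, $(k,E)\mapsto A(k)-E$ is a submersion into the Hermitian matrices. Thus crossings of multiplicity $m$ form a manifold of dimension $\nu+1-m^2$, which is empty if this number is negative. For $\nu\le2$ there are no crossings. For $\nu=3$ all crossings are Weyl points, and no two have the same $k$.*

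*(b) Every critical point has a nondegenerate Hessian.*

*(c) If $(k,E)$ and $(k',E)$ are critical points, then $k'=\pm k$.*

*(d) Every endpoint of a spectral gap is attained by a single band, at exactly one pair $\pm k$, with definite Hessian.*

*(e) If $\nu\le3$, the energies of critical points and Weyl points form a closed discrete set. Each of these energies comes from exactly one pair $\pm k$. The integrated density of states is smooth off this set.*

A "pair" is a single point when $k$ is symmetric. Theorem 1 follows from a general transversality theorem for jets of $A(k)$ of any order, at any finite number of points (Theorem 5).

Drouot [Dr, Conjecture 1] conjectured that the potentials in $C^\infty(\mathbb R^3/\mathbb Z^3)$ with only conical crossings form a dense open set. We settle both halves of this conjecture.

**Theorem 2.** *The set of real $V\in C^\infty(\mathbb R^3/\mathbb Z^3)$ for which all crossings are Weyl points is residual, hence dense, but it has empty interior. For every $E_*$, the set for which all crossings with $E\le E_*$ are Weyl points is open and dense.*

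For $\nu=0$, case (D) is the problem of vibrating membranes considered by Arnold [Ar].

**Theorem 3.** *Let $\nu=0$, so that $\Gamma$ is finite. In both cases, the following holds for all $p$ outside a set of infinite codimension. For any distinct eigenvalues with real eigenspaces $\mathcal E_1,\dots,\mathcal E_s$, the first-order perturbation map*
$$T_p\mathcal P\longrightarrow\bigoplus_j\operatorname{Sym}(\mathcal E_j)^\Gamma$$
*is onto. Here $\operatorname{Sym}(\mathcal E_j)^\Gamma$ denotes the symmetric operators commuting with $\Gamma$. Consequently:*

*(a) Let $\Gamma$ be trivial. Near such a $p$, preserving the multiplicities $m_j=\dim\mathcal E_j$ defines a submanifold of codimension $\sum_j\big(m_j(m_j+1)/2-1\big)$. These multiplicities do not occur together in a generic family with fewer parameters.*

*(b) For every finite $\Gamma$ and generic $p$, all real eigenspaces are irreducible representations of $\Gamma$.*

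### 1.3. Previous results

*Gap edges.* Klopp and Ralston [KR] proved generic simplicity. In dimension two, Filonov and Kachkovskiy [FK] proved that the extrema are isolated, and Parnovski and Shterenberg [PS] obtained nondegeneracy after enlarging the period.

The best result is due to Tao and Yang [TY]. For generic $L^\infty$ periodic potentials on $\mathbb R^d$, each gap edge is attained by one band, at finitely many points, nondegenerately. Their theorem concerns global extrema of bands. Theorem 1(d) is its counterpart for smooth potentials, with "finitely many" sharpened to one pair. It also covers perturbations of shape, for which we know of no earlier result.

*The whole band structure.* Colin de Verdière [C2] proved the Morse property for finitely many bands of small generic potentials in dimension two. Drouot [Dr] proved that crossings are generically conical when the matrix family can be perturbed arbitrarily. Beyond such cases, Theorem 1(a)–(c) and (e) are to our knowledge new, even for $-\Delta+V$ on $\mathbb R^2$.

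*Arnold's hypothesis.* Generic simplicity is classical [Uh], and Teytel [Te] studied the codimension of double eigenvalues. Transversality can fail for particular operators [C1]. Greilhuber and Kepplinger [GK] proved it outside a set of infinite codimension for an eigenvalue of a closed manifold, when the metric or its conformal factor varies. This is the closest precedent for Theorems 3 and 4. It does not cover boundary perturbations. For Theorem 3(b), see Pereira [Pe] for partial results on domains and Morozov–Shelukhin [MS] for closed manifolds.

*Method.* Transversality fails only if Bloch waves and their $k$-derivatives satisfy a quadratic identity. We linearize such an identity with respect to the medium and obtain a pseudodifferential operator. If its symbol is nonzero, the identity imposes infinitely many conditions on the medium. Proving genericity by showing that a linearization has infinite rank is an idea of Henry [He]; compare also [GK]. The main work here is the analysis of the symbol in §§4–5, which handles all energies and all $k$-derivatives together.

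## 2. Genericity

A map of Fréchet manifolds is *smooth* if all iterated directional derivatives exist and are jointly continuous. All our manifolds are second countable Baire spaces.

**Lemma 2.1.** *Let $F$ be a smooth map from an open subset of $\mathcal P\times\mathbb R^q$ to $\mathbb R^c$. For generic $p$, the derivative $\partial_zF$ is onto at every zero $(p,z)$ at which $dF$ is onto. In particular, there is no such zero if $c>q$.*

*Proof.* Work in a chart near a point where $dF$ is onto. There is a finite-dimensional subspace $Y$ such that $dF|_{Y\times\mathbb R^q}$ is onto on a neighbourhood of this point. Inside it choose a neighbourhood $C\times D$, with $C$ closed and $D$ a compact ball.

Consider the set of $p\in C$ for which some $z\in D$ has $F=0$ and $\partial_zF$ not onto. It is closed. By the finite-dimensional parametric transversality theorem, it meets each translate of $Y$ in a null set. Hence it is nowhere dense. Countably many such neighbourhoods suffice. ∎

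A *family* is an element $\gamma\in C^\infty(\Theta,\mathcal P)$, where $\Theta$ is a closed manifold. Evaluation at $\theta\in\Theta$ is a submersion. So the lemma also applies to generic families, through the map $(\gamma,(\theta,z))\mapsto F(\gamma(\theta),z)$.

We say that $\mathcal B\subset\mathcal P$ has **infinite codimension** if, for every $N$, it is covered by countably many sets
$$\{p:\ F(p,z)=0\text{ for some }z\},$$
where $F$ is a smooth submersion from an open subset of $\mathcal P\times\mathbb R^q$ to $\mathbb R^{q+N}$. The integer $q$ may vary from set to set. This property is preserved by countable unions. By Lemma 2.1, generic points and generic families avoid $\mathcal B$.

**Lemma 2.2.** *Let $F$ be a smooth map from an open subset of $\mathcal P\times\mathbb R^q$ to $C^\infty(U;\mathbb R^c)$. The set of $p$ for which some $z$ satisfies $F(p,z)=0$ and $\operatorname{rank}\partial_pF(p,z)=\infty$ has infinite codimension.*

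*Proof.* At such a point choose $q+N$ point evaluations of components of $F$ that are linearly independent on the range of $\partial_pF$. They define a submersion near the point, and it vanishes wherever $F$ does. Take a countable subcover. ∎

## 3. Quadratic identities between Bloch waves

### 3.1. Frames

Fix $(p_0,k_0)$ and a bounded interval whose endpoints are not eigenvalues of $H_{p_0}(k_0)$. For nearby $(p,k)$, the corresponding spectral subspace has a basis $\phi(p,k)=(\phi_1,\dots,\phi_m)$ that is orthonormal in $L^2(\Omega/L)$ and smooth in $(p,k)$. We regard it as a row and call it a *frame*. Then
$$H\phi=\phi A(p,k),\qquad A=A^*.\tag{1}$$

Here is the standard construction. In case (D), first pull back unitarily to a fixed domain, by an equivariant diffeomorphism equal to the identity away from $\Sigma$. After conjugation by $e^{i(k-k_0)\cdot x}$, the quadratic forms have a fixed domain and depend smoothly on $(p,k)$. Apply the Riesz projection to an orthonormal basis chosen at $(p_0,k_0)$, and multiply by the inverse square root of the Gram matrix. Elliptic regularity gives smooth dependence in $C^\infty$, in the interior and up to $\Sigma$.

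If $k_0$ is symmetric, we start from a real basis. The construction then gives
$$\phi(p,k_0-\kappa)=\overline{\phi(p,k_0+\kappa)},\qquad A(p,k_0-\kappa)=\overline{A(p,k_0+\kappa)}.\tag{2}$$
If $\nu=0$, the frame is real and $\Gamma$ acts on it by matrices independent of $p$.

### 3.2. Kernels

Take finitely many frames $\phi^j$, quasimomenta $k_j$ and an integer $N$. Let $u$ be the column of real and imaginary parts of all components of $\partial_k^\alpha\phi^j(p,k_j)$, $|\alpha|\le N$. Differentiating (1) in $k$ gives
$$Hu=Mu.\tag{3}$$
Here $M$ is a real matrix, independent of $x$ and smooth in the parameters. It is block triangular, and its eigenvalues are those of the matrices $A^j(p,k_j)$. They are therefore real. In case (D) they are positive, and $u=0$ on $\Sigma$.

A *kernel* is a function
$$K(x,y)=u(x)^TCu(y),\qquad C\text{ real and symmetric}.$$
It is *stationary* if $H_xK=H_yK$. In that case $H_yK=\frac12u(x)^T(CM+M^TC)u(y)$ is again a stationary kernel.

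Put $X=\Omega$ in case (P) and $X=\Sigma$ in case (D). Let $\mathbf n$ be the outer normal to $\Sigma$. The *density* of $K$ is the function on $X$ given by
$$\rho_K=u^TCu\quad\text{in (P)},\qquad \rho_K=f^TCf,\quad f=\partial_{\mathbf n}u,\quad\text{in (D)}.$$
It depends only on $K$.

Call $p$ **versal** if no nonzero stationary kernel has a density that vanishes on a nonempty open subset of $X$.

**Theorem 4.** *In both cases, and for every $\Gamma$, the non-versal $p$ form a set of infinite codimension.*

The proof occupies the rest of §3 and §§4–5.

### 3.3. Reduction to a symbol computation

Choose countably many frames with the following property: for every $(p,k)$ and $E_*$, one of them is defined at $(p,k)$ and includes all eigenvalues below $E_*$. Any other frame is locally one of these multiplied by a smooth matrix. By the Leibniz rule, every kernel therefore belongs to one of countably many smooth families $K(p,z)$, where $z=(k_1,\dots,k_s,C)$ is finite-dimensional.

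Fix a countable atlas on $\mathcal P$. In each chart, $X$ is identified with a fixed manifold. Choose on it a countable base of relatively compact coordinate balls. Let $\mathcal B$ be the set of $p$ satisfying at least one of the following conditions.

1. For one of our families, some $z$ and some basic ball $U$, the function $\rho_{K(p,z)}|_U$ vanishes and its derivative in $p$ has infinite rank.
2. We are in case (D), $d\ge3$, and an open piece of $\Sigma$ consists of umbilic points.

By Lemma 2.2, $\mathcal B$ has infinite codimension. For condition 2, take $F$ to be the trace-free second fundamental form on a basic ball. Its linearization is a differential operator whose principal part is, up to sign, the trace-free Hessian. So it has infinite rank.

We prove that every $p\notin\mathcal B$ is versal. Suppose that a nonzero stationary kernel has zero density on an open set. Shrink this set to a basic ball $U$ whose $\Gamma$-translates are disjoint. In case (D) with $d\ge3$, arrange also that $U$ has no umbilic points.

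This is possible because points with trivial stabilizer are dense in $X$. Indeed, a nontrivial isometry cannot fix an open subset of $\Omega$. If it fixed an open piece of $\Sigma$, it would be a reflection exchanging the two sides of $\Sigma$.

Every $w\in C_c^\infty(U)$ extends to an invariant perturbation. It is a variation of $V$ in case (P) and an outward normal velocity in case (D). A dot denotes the derivative in this direction, with $z$ fixed. In particular, $\dot u$ is taken at a fixed point of space. Since $p\notin\mathcal B$, for each kernel in our families with $\rho_K|_U=0$, the map
$$w\longmapsto\dot\rho_K|_U$$
has finite rank. We extend it complex-linearly.

The map $w\mapsto(\dot u,\dot M)$ is continuous from $C^\infty$, with $\dot u$ measured in $C^2$ near $\overline U$. Hence it extends continuously to compactly supported $w$ in a Sobolev space $W^{\sigma,2}(U)$, for some large $\sigma$. The linearized equations below persist for these $w$. Moreover, $\dot\rho_K|_U$ stays in the same finite-dimensional space of smooth functions. This gives the following principle.

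**(★)** *Let $Q$ be a classical pseudodifferential operator on $U$. If $\dot\rho_K-Qw$ is smooth for all such $w$, then every homogeneous term of the symbol of $Q$ vanishes.*

Indeed, $Qw$ is always smooth. If the symbol were nonzero, $Q$ would be elliptic at some covector. A function $w$ with that covector in its wave front set would then give a contradiction.

We also need an elementary lemma.

**Lemma 3.1.** *Let $g,f:U\to\mathbb R^c$ be smooth, with $g(x)^T\partial^\alpha f(x)=0$ for all $x\in U$ and all $\alpha$. Then $g(x)^Tf(y)=0$ on $U'\times U'$ for some ball $U'\subset U$.*

*Proof.* Let $J(x)$ be the span of all $\partial^\alpha f(x)$. On a small ball $U'$ around a point where its dimension is maximal, $J$ has a basis consisting of finitely many derivatives of $f$. The derivatives of this basis lie in $J$, so $J$ is constant on $U'$. Thus $f(y)\in J$ and $g(x)\perp J$. ∎

## 4. Proof of Theorem 4 for potentials

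Differentiating (3) gives
$$(H-M)\dot u=-wu+\dot Mu,\qquad\dot\rho_K=2u^TC\dot u.$$
Let $G$ be a properly supported parametrix of the elliptic system $H-M$ on $U$. Since $\dot Mu$ is smooth, $\dot u+G(wu)$ is smooth. By (★), the operator $w\mapsto u^TC\,G(wu)$ has zero symbol.

Write $\xi=\tau\omega$ with $|\omega|=1$. Let $\sum_{j\ge0}\tau^{-2-j}v_j(x,\omega)$ be the symbol of $w\mapsto G(wu)$. It is determined by
$$(\tau^2-2i\tau\,\omega\cdot\nabla+H-M)\sum_j\tau^{-2-j}v_j\sim u.$$
Thus $v_0=u$ and, with $v_{-1}=0$,
$$v_j=2i\,\omega\cdot\nabla v_{j-1}-(H-M)v_{j-2}\qquad(j\ge1).$$

For any scalar differential operator $P$, equation (3) gives $(H-M)Pu=[H,P]u$. By induction $v_j=P_ju$, where
$$P_{-1}=0,\qquad P_0=1,\qquad P_j=2i\,\omega\cdot\nabla\circ P_{j-1}-[H,P_{j-2}].$$
These are scalar operators, and the matrix $M$ no longer appears in them. Moreover, $P_j-(2i\,\omega\cdot\nabla)^j$ has order at most $j-1$.

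Vanishing of the symbol says that $u^TCP_ju=0$ on $U$ for all $j$ and $\omega$. Suppose that $u^TC\partial^\alpha u=0$ for $|\alpha|<j$. Then $u^TC(\omega\cdot\nabla)^ju=0$ for all $\omega$, so the same holds for $|\alpha|=j$. By induction and Lemma 3.1, $K=0$ on some $U'\times U'$.

A linear combination $v$ of the components of $u$ that vanishes on $U'$ is zero. Otherwise a suitable polynomial in $H$, applied to $v$, would give a nonzero solution of $(H-E)\tilde v=0$ vanishing on $U'$. This contradicts unique continuation on the connected set $\Omega$ [Aro].

Applying this first in $y$ and then in $x$ gives $K=0$, a contradiction. ∎

## 5. Proof of Theorem 4 for domains

Put $n=d-1$.

### 5.1. The Dirichlet-to-Neumann symbol

Use boundary normal coordinates $(x,t)$, where $t$ is the distance to $\Sigma$. The metric is $dt^2+g_t$. Set
$$r=|\xi|_{g_t},\qquad S(\xi)=\tfrac12\partial_t(r^2),\qquad h=\operatorname{tr}S.$$
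At $t=0$, the quadratic form $S$ is the second fundamental form. We have $\Delta=\partial_t^2-h\partial_t+\Delta_t$, where $\Delta_t$ is the Laplacian of $g_t$.

We use the standard factorization, as in [LU, §1]. There is a smooth family of classical tangential pseudodifferential operators $\Lambda_E(t)$, with principal symbol $r$, satisfying
$$\Lambda_E^2-\partial_t\Lambda_E+h\Lambda_E+\Delta_t+E\equiv0\tag{4}$$
modulo smoothing operators. Equivalently,
$$\Delta+E\equiv(\partial_t-h-\Lambda_E)(\partial_t+\Lambda_E).$$

Equation (4) determines the homogeneous terms of the symbol recursively, and they are polynomials in $E$. Substituting the constant matrix $M$ for $E$ gives the same factorization for $\Delta+M$, with an operator $\Lambda_M$ whose principal symbol is scalar.

Let $v$ be $C^2$ near $U$ and smooth off a compact subset of $U$. If $(\Delta+M)v$ is smooth up to $\Sigma$, then
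$$\partial_{\mathbf n}v-\Lambda_M(0)(v|_\Sigma)\in C^\infty(U).\tag{5}$$
The usual proof applies. After a cutoff, $(\partial_t+\Lambda_M)v$ solves a parabolic equation in the direction of decreasing $t$, with smooth data. It is therefore smooth at $t=0$.

Let $a\sim r+a_0+\cdots$ be the symbol of $\Lambda_0$, and let $\beta$ be the symbol of $B=\Lambda_E-\Lambda_0$. The superscript "ev" denotes the part even in $\xi$.

In degree 1 of (4), the term $-i\partial_\xi r\cdot\partial_xr$ and the first-order symbol of $\Delta_t$ are odd. The even part reads $2ra_0^{\rm ev}-\partial_tr+hr=0$. Hence
$$\mu:=a_0^{\rm ev}=\frac12\Big(\frac{S(\xi)}{r^2}-h\Big).\tag{6}$$

Subtracting (4) for $E=0$ from (4) gives
$$\Lambda_0B+B\Lambda_0+B^2-\partial_tB+hB+E\equiv0.$$
Thus $B$ has order $-1$, and $2r\beta_{-1}+E=0$. In degree $-1$, the terms containing one $\xi$-derivative are odd. The even part is
$$2r\beta_{-2}^{\rm ev}+(2\mu+h)\beta_{-1}-\partial_t\beta_{-1}=0.$$
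Since $\partial_t\beta_{-1}=-\beta_{-1}S/r^2$, we obtain
$$\beta_{-1}=-\frac{E}{2r},\qquad\beta_{-2}^{\rm ev}=\frac{E\,S(\xi)}{2r^4}.\tag{7}$$

If $n=1$, write $g_t=\gamma^2dx^2$ and $D=-i\partial$. The operators $\pm\gamma^{-1}D_x$ solve (4) exactly for $E=0$. The recursion treats $\xi>0$ and $\xi<0$ separately. So in an arclength coordinate, at $t=0$,
$$a\sim|\xi|\quad\text{with no lower-order terms.}\tag{8}$$

### 5.2. The linearized identity

Let $\rho_K=0$ on $U$. Differentiating the equation and the boundary condition gives
$$(\Delta+M)\dot u=-\dot Mu,\qquad\dot u|_\Sigma=-wf.$$

Follow a boundary point moving with velocity $w\mathbf n$. The derivative of $f$ along it is $\partial_{\mathbf n}\dot u+w\,\partial_{\mathbf n}^2u$. The variation of $\mathbf n$ does not contribute, because it is tangential and $\nabla u$ is normal. Since $\Delta u=-Mu=0$ on $\Sigma$, we have $\partial_{\mathbf n}^2u=-hf$. This term contributes $-2wh\rho_K=0$ to $\dot\rho_K$. A tangential velocity contributes a derivative of $\rho_K$, which also vanishes on $U$. Therefore
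$$\dot\rho_K=2f^TC\,\partial_{\mathbf n}\dot u\quad\text{on }U.$$

By (5) and (★), the operator $w\mapsto f^TC\Lambda_M(wf)$ has zero symbol. Put $K_\Sigma(x,y)=f(x)^TCf(y)$, and let $\beta_M$ be $\beta$ with $M$ substituted for $E$. The composition formula gives
$$\sum_\alpha\frac1{\alpha!}\,\partial_\xi^\alpha a\;D_y^\alpha K_\Sigma(x,y)\big|_{y=x}+\sum_\alpha\frac1{\alpha!}\,f^TC(\partial_\xi^\alpha\beta_M)D^\alpha f\sim0.\tag{9}$$
The even and odd parts of each homogeneous term vanish separately. At any given point we may take coordinates in which $r=|\xi|$.

### 5.3. Reduction to one energy

**Claim.** *If $K$ is stationary and $\rho_K=0$ on $U$, then $e:=\rho_{H_yK}=f^TCMf$ vanishes on $U$.*

Fix $x\in U$. The function $K_\Sigma$ is symmetric and vanishes on the diagonal, so its first derivatives vanish there too. Write $K_\Sigma(x,x+z)=T(z)+O(|z|^3)$, with $T$ a quadratic form. By (6) and (7), the even parts of (9) in degrees $-1$ and $-2$ are
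$$-T(\partial_\xi)r-\frac{e}{2r}=0,\qquad-T(\partial_\xi)\mu+\frac{e\,S(\xi)}{2r^4}=0.\tag{10}$$

On unit vectors $\omega$, the first equation says $\operatorname{tr}T-T(\omega)=-e/2$. If $n=1$, this gives $e=0$.

If $n\ge2$, it gives $T(z)=c|z|^2$ and $e=-2(n-1)c$ for some $c$. On the unit sphere, $\Delta_\xi\mu=h-nS(\omega)$. The second equation in (10) becomes
$$-c\big(h-nS(\omega)\big)-(n-1)c\,S(\omega)=c\big(S(\omega)-h\big)=0.$$
Since $x$ is not umbilic, $S(\omega)$ is not constant. Hence $c=0$ and $e=0$. This proves the claim.

The stationary kernels with zero density on $U$ thus form a nonzero vector space invariant under $H_y$. Each of them is annihilated by the characteristic polynomial of its matrix $M$, evaluated at $H_y$. So this space contains an eigenvector. We may therefore assume that
$$K\ne0,\qquad H_xK=H_yK=EK,\qquad E>0.$$
Then $f(x)^TCM^jf(y)=E^jK_\Sigma(x,y)$ for all $j$, and (9) becomes the scalar identity
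$$\sum_\alpha\frac1{\alpha!}\,\partial_\xi^\alpha(a+\beta)\;D_y^\alpha K_\Sigma(x,y)\big|_{y=x}\sim0.\tag{11}$$

### 5.4. One energy

Suppose first that all $y$-derivatives of $K_\Sigma$ vanish on the diagonal of $U$. By Lemma 3.1, $K_\Sigma=0$ on some $U'\times U'$. A solution of $(\Delta+E)v=0$ in $\Omega$ with zero Cauchy data on $U'$ vanishes, by Holmgren's theorem and interior analyticity. Apply this to $y\mapsto\partial_{\mathbf n_x}K(x,y)$ for $x\in U'$, and then to $x\mapsto K(x,y)$. We obtain $K=0$, a contradiction.

Hence, at some $x\in U$,
$$K_\Sigma(x,x+z)=T(z)+O(|z|^{m+1}),$$
where $T\ne0$ is a homogeneous polynomial of degree $m\ge2$.

If $n=1$, use an arclength coordinate. By (7) and (8), the term of degree $-1-m$ in (11) is $-\frac E2T(D_\xi)|\xi|^{-1}$. It is nonzero, a contradiction.

Let $n\ge2$. In (11), take the term of degree $1-m$, and the part of parity $(-1)^m$ in degree $-m$. They give
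$$T(\partial_\xi)|\xi|=0,\qquad T(\partial_\xi)\mu=0\qquad(\xi\ne0).$$
As distributions on $\mathbb R^n$, both expressions are supported at the origin. Their Fourier transforms are therefore polynomials.

*If $n$ is even,* use the first equation. Away from zero, the Fourier transform of $|\xi|$ is a nonzero multiple of $|z|^{-n-1}$. Hence $T(z)|z|^{-n-1}$ is a polynomial.

*If $n\ge3$ is odd,* use the second equation. Away from zero, the Fourier transform of $\mu$ is a nonzero multiple of
$$S(\partial_z)|z|^{2-n}=n(n-2)\,S^\circ(z)\,|z|^{-n-2}.$$
Here $S^\circ$ is the trace-free part of $S$, which is nonzero because $x$ is not umbilic. Hence $T(z)S^\circ(z)|z|^{-n-2}$ is a polynomial.

In both cases an odd power of $|z|$ is a rational function, which is false. This completes the proof of Theorem 4. ∎

## 6. The transversality theorem

Let $\Gamma=L$. Fix an order $N$ and multiplicities $m_1,\dots,m_s$. For each $j$ make one of two choices.

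* $\mathcal T_j$ is the set of non-symmetric quasimomenta, and $\mathcal J_j$ is the space of $N$-jets at $0$ of Hermitian $m_j\times m_j$ matrix functions $Z_j(\kappa)$, $\kappa\in\mathbb R^\nu$.
* $\mathcal T_j$ is a single symmetric quasimomentum, and $\mathcal J_j$ is the subspace of those jets that satisfy $Z_j(-\kappa)=\overline{Z_j(\kappa)}$.

Put $\mathcal T=\prod\mathcal T_j$ and $\mathcal J=\bigoplus\mathcal J_j$. Jets of unitary matrix functions, subject to the same reality condition at symmetric points, act on $\mathcal J$ by conjugation. This *gauge action* expresses a change of frames.

A submanifold $\mathcal W\subset\mathcal T\times\mathcal J$ is *admissible* if it is gauge invariant and, at each of its points,
$$Z_j(0)=E_jI\ \text{ is scalar},\qquad(k_i,E_i)\ne(\pm k_j,E_j)\quad(i\ne j).\tag{12}$$

Whenever $E_j$ is an eigenvalue of $H_p(k_j)$ of multiplicity $m_j$, take frames isolating these eigenvalues, satisfying (2) at symmetric points. They define a local map into $\mathcal T\times\mathcal J$:
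$$\Psi(p,k_1,\dots,k_s)=\big(k_j,\ \text{the $N$-jet of }\kappa\mapsto A^j(p,k_j+\kappa)\big)_{j=1}^s.$$
By gauge invariance, transversality of $\Psi$ to $\mathcal W$ does not depend on the frames.

**Theorem 5.** *Let $\mathcal W$ be admissible. The maps $\Psi$ are transversal to $\mathcal W$ wherever $p$ is versal. For generic $p$, all the maps $\Psi(p,\cdot)$ are transversal to $\mathcal W$. For a generic family $\gamma$, so are the maps $(\theta,k_1,\dots,k_s)\mapsto\Psi(\gamma(\theta),k_1,\dots,k_s)$.*

*Proof.* The last two assertions follow from the first. Apply Theorem 4 and Lemma 2.1 to countably many frames and local defining equations of $\mathcal W$.

Let $p$ be versal and $\Psi(p,k_1,\dots,k_s)\in\mathcal W$. The gauge directions are the commutators $[A^j,B_j]$, where $B_j$ is an anti-Hermitian jet satisfying the reality condition at symmetric points. They are tangent to $\mathcal W$. It suffices to show that they span $\mathcal J$ together with the variations $(\dot A^j)_j$. Let $\ell=(\ell_j)$ be a real linear functional annihilating all of these. We show that $\ell=0$.

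*Step 1: extension of $\ell_j$.* At a symmetric point, put $\iota Z(\kappa)=\overline{Z(-\kappa)}$. Extend $\ell_j$ to all Hermitian jets by requiring $\ell_j\circ\iota=\ell_j$. Since $\iota A^j=A^j$, every anti-Hermitian jet $B$ satisfies
$$\ell_j([A^j,B])=\ell_j\big([A^j,\tfrac12(B+\iota B)]\big)=0.$$
Now extend each $\ell_j$ complex-linearly to all matrix jets. It then annihilates every commutator with $A^j$, and $\ell_j(Z^*)=\overline{\ell_j(Z)}$. At a symmetric point we also have $\ell_j(\iota Z)=\overline{\ell_j(Z)}$.

*Step 2: a stationary kernel.* Define
$$Z^j_{xy}(\kappa)=\phi^j(k_j+\kappa;x)^*\,\phi^j(k_j+\kappa;y),\qquad K_j(x,y)=\ell_j(Z^j_{xy}).$$
Then $K_j(y,x)=\overline{K_j(x,y)}$. At a symmetric point $K_j$ is real, by (2). By (1),
$$(H_x-H_y)K_j=\ell_j([A^j,Z^j_{xy}])=0.$$
Thus $K=\sum_j\operatorname{Re}K_j$ is a stationary kernel. Its density is $L$-periodic.

*Step 3: $K=0$.* Differentiate (1), multiply by $\phi^*$ and integrate over $\Omega/L$. In case (D), use Green's formula and $\dot\phi|_\Sigma=-w\,\partial_{\mathbf n}\phi$. With $B=\int_{\Omega/L}\phi^*\dot\phi$, we obtain
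$$\dot A-[A,B]=\begin{cases}\displaystyle\int_{\Omega/L}w\,\phi^*\phi&\text{in (P)},\\[2mm]\displaystyle-\int_{\Sigma/L}w\,(\partial_{\mathbf n}\phi)^*\partial_{\mathbf n}\phi&\text{in (D)}.\end{cases}\tag{13}$$
Applying $\ell$ gives $\int_{X/L}w\rho_K=0$ for all $w$. Hence $\rho_K=0$, and $K=0$ by versality.

*Step 4: each $K_j=0$.* As a function of $y$, $K_j$ lies in a joint generalized eigenspace of $H$ and the translations by $l\in L$, with eigenvalues $E_j$ and $e^{ik_j\cdot l}$. For $\overline{K_j}$, replace $k_j$ by $-k_j$. By (12) these joint eigenvalues are distinct, except that $k_j=-k_j$ at a symmetric point, where $K_j=\overline{K_j}$. Distinct joint generalized eigenspaces are linearly independent. So every $K_j$ vanishes.

*Step 5: each $\ell_j=0$.* Replacing $y$ by $y+l$ gives $\ell_j(e^{i\kappa\cdot l}Z^j_{xy})=0$ for all $l\in L$. The jets of the functions $e^{i\kappa\cdot l}$ span all scalar jets, because a polynomial vanishing on $L$ vanishes on its linear span.

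The components of $\phi^j(k_j)$ are linearly independent, so the matrices $Z^j_{xy}(0)$ span all $m_j\times m_j$ matrices. Choose a basis among them. Every matrix jet is a combination of the corresponding $Z^j_{xy}$, with scalar jets as coefficients. Hence $\ell_j=0$. ∎

## 7. Proofs of Theorems 1–3

### Proof of Theorem 1

We apply Theorem 5 to countably many admissible manifolds. A manifold of codimension greater than $\dim\mathcal T$ is generically avoided.

**(a)** Take $s=1$ and $\mathcal W=\{Z(0)\text{ is scalar}\}$. At a symmetric point its codimension is $m(m+1)/2-1$, while $\dim\mathcal T=0$. This forces $m=1$. Elsewhere, transversality says exactly that $(k,E)\mapsto A(k)-E$ is a submersion. This gives the dimension formula.

For $\nu=3$, a crossing must then have $m=2$ and $db$ invertible. Two such crossings with equal $k$ and different energies impose $3+3+3$ conditions on six variables. So they do not occur.

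**(b)** Take $m=1$. At non-symmetric points, transversality to $\{\nabla Z(0)=0\}$ is nondegeneracy of the Hessian. At a symmetric point, the 2-jets in $\mathcal J$ consist of an arbitrary value and an arbitrary symmetric Hessian. The degenerate Hessians form finitely many submanifolds of positive codimension, and these are avoided.

**(c)** Being a critical point imposes exactly $\dim\mathcal T_j$ conditions. So does being a Weyl point when $\nu=3$. For two such points with $k_1\ne\pm k_2$, the equation $E_1=E_2$ is one further condition. This configuration is therefore avoided. This proves (c) and the uniqueness assertion in (e).

**(d)** Suppose that a gap edge $E$ is attained at $k$. Then $A(\cdot)-E$ is semidefinite near $k$ and vanishes at $k$. Hence $dA(k)=0$, and (a) forces $m=1$. So $(k,E)$ is a critical point and an extremum. Now apply (b) and (c).

**(e)** Near a Weyl point use $y=b(k)$ as a coordinate. The two bands are $b_0(y)\pm|y|$. The condition $|\nabla_yb_0(0)|=1$ defines a hypersurface in the manifold of 1-jets of Weyl points. It is gauge invariant, because the gauge action on these jets only rotates $b$. It has total codimension four, so it is avoided.

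Consequently the gradients $\nabla_yb_0\pm y/|y|$ do not vanish near a Weyl point. Together with (a) and (b), this shows that critical points and crossings form a closed discrete subset of $\mathbb T^\nu\times\mathbb R$. There are therefore finitely many below any given energy. Near any other energy, each volume $|\{k:\lambda_j(k)\le E\}|$ is smooth in $E$, by the implicit function theorem. The integrated density of states is a constant multiple of the locally finite sum of these volumes. ∎

The same count restricts the location of gap edges, which is the question studied in [BP]. Fix a hypersurface in $\mathbb T^\nu$, such as a face of the Brillouin zone. A non-symmetric critical point on it imposes $\nu+1$ conditions. So generically each gap edge is attained either at a symmetric point or off that hypersurface.

### Proof of Theorem 2

Residuality follows from Theorem 1(a). That statement also gives the additional requirement in [Dr] that at most one crossing occurs at each $k$.

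For openness below $E_*$, suppose that $V_i\to V$ and that each $V_i$ has a non-Weyl crossing with energy at most $E_*$. A subsequence of these crossings converges to a crossing of $V$. The limit cannot be a Weyl point, because a frame of rank two with invertible $db$ persists nearby.

It remains to show that potentials with a non-Weyl crossing are dense. It suffices to approximate a real trigonometric polynomial $V$, with mean $V_0$. Choose a nonzero $\omega\in2\pi\mathbb Z^3$ that is not orthogonal to any nonzero frequency of $V$. There are real trigonometric polynomials $\psi,\eta$ with
$$2\omega\cdot\nabla\psi=V_0-V,\qquad\omega\cdot\nabla\eta=-\Delta\psi.$$

For a large integer $\tau$, put $\varepsilon=\tau^{-2}$ and $R=(1+\varepsilon\eta)^{1/2}$. Let $\chi$ be the periodic solution with mean zero of
$$\operatorname{div}(R^2\nabla\chi)=-\operatorname{div}(\eta\nabla\psi).$$
By elliptic estimates, $\chi$ stays bounded in $C^\infty$ as $\tau\to\infty$. The phase
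$$\Phi=\tau(\omega\cdot x+\varepsilon\psi+\varepsilon^2\chi)$$
satisfies $\operatorname{div}(R^2\nabla\Phi)=0$ exactly. Therefore $Re^{i\Phi}$ is a periodic eigenfunction of $-\Delta+V_\tau$ with eigenvalue $E=\tau^2|\omega|^2+V_0$, where
$$V_\tau=E+\frac{\Delta R}{R}-|\nabla\Phi|^2=V+O(\varepsilon)\quad\text{in }C^\infty.$$

The potential $V_\tau$ is real and $\Phi$ is not constant. So $Re^{\pm i\Phi}$ are independent eigenfunctions, and $(0,E)$ is a crossing. If its multiplicity exceeds two, it is not a Weyl point. If the multiplicity is two, (2) shows that $dA(0)$ has purely imaginary entries. Then $db$ has rank at most one, and again it is not a Weyl point. ∎

### Proof of Theorem 3

Let $p$ be versal, and choose real frames $\phi^j$ for the eigenspaces. For nearby parameters, the matrices $A^j$ lie in the fixed spaces $\operatorname{Sym}(\mathcal E_j)^\Gamma$. At $p$ they are scalar. So their variations are the right-hand sides of (13), which define the first-order perturbation map.

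Suppose that $(C_j)\in\bigoplus_j\operatorname{Sym}(\mathcal E_j)^\Gamma$ is orthogonal to its range. The kernel
$$K(x,y)=\sum_j\phi^j(x)\,C_j\,\phi^j(y)^T$$
is stationary. Its density is $\Gamma$-invariant and orthogonal to every invariant $w$, so it vanishes. By versality $K=0$. Since the eigenfunctions are linearly independent, every $C_j$ is zero. With Theorem 4, this proves the surjectivity statement.

Thus
$$F(p,E_1,\dots,E_s)=\big(A^j(p)-E_jI\big)_{j=1}^s$$
is a submersion at each zero with $p$ versal. Part (a) follows from the implicit function theorem, applied to the trace-free parts of the $A^j$, and from Lemma 2.1 for families.

For (b), take $s=1$. If $\mathcal E_1$ is reducible, the orthogonal projection onto a proper nonzero invariant subspace is a non-scalar element of $\operatorname{Sym}(\mathcal E_1)^\Gamma$. Then $F$ has at least two components and only one auxiliary variable. By Lemma 2.1 and Theorem 4, it has no zero for generic $p$. Countably many frames cover all reducible eigenspaces of each dimension, which proves (b). ∎
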